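# Sharp stability of the multi-bubble isoperimetric inequalities via quantitative calibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp quantitative isoperimetric inequality for standard $k$-bubbles in $\mathbb R^n$ and $\mathbb S^n$, for all $n\ge2$ and $2\le k\le n+1$. The perimeter deficit controls both the squared asymmetry and the tilt of the interfaces. We prove the corresponding Gaussian inequality with a constant independent of the dimension. We also show that standard bubbles in hyperbolic space are strict local minimizers in $L^1$, modulo isometries. The proofs extend the quantitative calibrations of Hensel and Laux to clusters, and use no regularity theory for almost minimizing clusters.

## 1. Introduction

Let $M$ be $\mathbb R^n$, $\mathbb S^n$, $\mathbb H^n$ or Gauss space $\mathbb G^n$, with $n\ge2$. In $\mathbb G^n$, volume $V$ and area carry the standard Gaussian weight, and the isometries are the orthogonal maps.

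Put $q=k+1$. A *$k$-cluster* is a Borel partition $E=(E_1,\dots,E_q)$ of $M$ into sets of finite perimeter, with $V(E_i)<\infty$ for $i<q$. Its interfaces are $S_{ij}=\partial^*E_i\cap\partial^*E_j$, with unit normal $\nu_{ij}$ pointing into $E_j$. Their total area is $P(E)$. We measure the distance from a cluster $\Omega$ by
$$\|E-\Omega\|=\sum_iV(E_i\triangle\Omega_i),\qquad 
\operatorname{Exc}(E,\Omega)=\sum_{i<j}\int_{S_{ij}}\min\{1,\operatorname{dist}((x,\nu_{ij}),N_{ij})^2\}.$$
Here $N_{ij}$ is the subset of the unit tangent bundle formed by the oriented normals of the $ij$-interface of $\Omega$.

### Previous results

*Minimality.* For $k\le n+1$, standard bubbles are the unique minimizers of $P$ at given volumes in $\mathbb R^n$ and $\mathbb S^n$, up to isometry. After the double bubble theorem, Milman and Neeman proved this for $k\le\min(4,n)$ [MN2], and for $k=5\le n$ on the sphere [MN3]. The full range is proved in recent preprints of Wang [W1, W2] and Xu [X]; see also [C]. The Gaussian theorem, for $k\le n$, is due to Milman and Neeman [MN1]. In $\mathbb H^n$, minimality is known for double bubbles and for planar triple bubbles (see [W1, W3]). Milman and Xu [MX] proved nonnegativity of the second variation for all standard bubbles when $n\ge3$.

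*Quantitative stability.* For one bubble the sharp results are [FMP, FJ, BBJ]. Cicalese, Leonardi and Maggi [CLM] proved the sharp asymmetry estimate for planar double bubbles. Zhang [Z] recently extended it to double bubbles in $\mathbb R^n$, using regularity theory near triple junctions and Di Matteo's nondegeneracy theorem [DM]. In Gauss space, Heilman [He] gave a first-moment stability estimate for three cells, and a conditional one for more cells. Its stated consequence for the asymmetry has a non-optimal exponent. I know of no sharp estimate for $k\ge3$ in any of these spaces.

### New results

**Theorem A.** Let $\Omega$ be a standard $k$-bubble in $\mathbb R^n$ or $\mathbb S^n$, with $2\le k\le n+1$. There is $C=C(\Omega)$ such that every $k$-cluster $E$ with the volumes of $\Omega$ satisfies, for some isometry $g$,
$$\|E-g\Omega\|^2+\operatorname{Exc}(E,g\Omega)\le C\,\big(P(E)-P(\Omega)\big).\tag{1}$$

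**Theorem B.** Let $k\ge2$ and $v\in(0,1)^{k+1}$ with $\sum v_i=1$. There is $C=C(v)$ with the following property. For every $n\ge k$ and every $k$-cluster $E$ in $\mathbb G^n$ with volumes $v$, there is a standard cluster $\Omega$ with volumes $v$ whose constant normals $\nu^\Omega_{ij}$ satisfy
$$\|E-\Omega\|^2+\sum_{i<j}\int_{S_{ij}}|\nu_{ij}-\nu_{ij}^\Omega|^2\le C\,\big(P(E)-P(\Omega)\big).$$

**Theorem C.** Let $\Omega$ be a standard bubble, or more generally an equilateral cluster (Section 2), in $\mathbb R^n$, $\mathbb S^n$ or $\mathbb H^n$. There are $\varepsilon_0,C>0$ such that every $E$ with the volumes of $\Omega$ and $\|E-\Omega\|\le\varepsilon_0$ satisfies (1) for some isometry $g$.

Theorem C gives the local form of the hyperbolic multi-bubble conjecture. It also applies to the 7-bubble in $\mathbb R^3$ with a cubical inner cell, whose infinitesimal stability was shown in [MX].

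Theorem A uses the minimality theorem quoted above, and only to pass from local to global. Theorems B and C do not depend on the recent minimality preprints. The constants come from compactness and are not explicit.

### Method

Hensel and Laux [HL] calibrate the ball by a vector field whose length drops quadratically away from the sphere. The deficit then equals a coercive relative energy minus a bulk term, and slicing reduces an arbitrary competitor to a graph. They suggest that this should extend to clusters.

We combine their idea with paired calibrations [LM], localized in the spirit of [FHLS]. Junctions of every codimension now occur. We show that no bulk energy concentrates at them (Lemma 2(e)), and that the linearized matching condition follows from the energy bound alone (Proposition 3). We then identify the kernel of the second variation (Proposition 4).

## 2. A common model

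Put $m=n-1$. We work on a space $X$ of curvature $\kappa\in\{0,1\}$, with an area density $\rho$, a volume density $\sigma$, and vectors $c_1,\dots,c_q$, where $q\ge2$.

**Case S** ($\kappa=1$). Let $X=\mathbb S^n$. The $c_i\in\mathbb R^{n+1}$ are the vertices of a regular simplex with unit edges. If $n\ge3$, we also allow the vertices of an $(n+1)$-dimensional convex polytope whose facets are such simplices. Let
$$w=a+\langle b,x\rangle,\qquad M=\{w>0\},\qquad \rho=w^{-m},\qquad\sigma=w^{-n}.$$
With the metric $w^{-2}g_{\mathbb S^n}$, $M$ is the space form of curvature $a^2-|b|^2$. Put $\mu=ma$ and $\lambda_i=-m\langle b,c_i\rangle$.

**Case G** ($\kappa=0$). Let $X=M=\mathbb R^n$. The $c_i\in\mathbb R^n$ are the vertices of a regular simplex with unit edges, and $\rho=\sigma$ is the standard Gaussian density centred at a point $b$. Put $\mu=1$ and $\lambda_i=\langle b,c_i\rangle$.

In both cases write $c_{ij}=c_i-c_j$, and similarly for $\ell,\lambda,\xi$. Set
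$$\ell_i=\langle c_i,x\rangle,\qquad d_i=\ell_i-\min_l\ell_l,\qquad I(x)=\{i:d_i(x)=0\}.$$
The cells, interfaces and triple junctions are
$$\Omega_i=\{I=\{i\}\}\cap M,\qquad \Sigma_{ij}=\{I\supset\{i,j\}\},\qquad \Sigma_{ijl}=\{I=\{i,j,l\}\}.$$
Let $\Sigma=\bigcup\Sigma_{ij}$. We assume $\Sigma\subset M$, and label the cells so that $I=\{q\}$ on the connected set $X\setminus M$.

In Case S we call $\Omega$ an *equilateral cluster*. Simplices give the standard bubbles, which are the Möbius images of the symmetric partition of $\mathbb S^n$. The cross-polytope in $\mathbb R^4$ gives the cubical bubble. Case G gives the standard Gaussian clusters.

In Sections 2–6, integrals, normals and derivatives refer to the unweighted metric of $X$, and $\int_\Sigma$ means $\sum_{i<j}\int_{\Sigma_{ij}}$. We write $\Pi$ for the projection onto $T_xX$.

The $c_i$ with $i\in I(x)$ span a regular simplex, and $\nabla\ell_{ij}(x)=c_{ij}$ for $i,j\in I(x)$. Each nonempty $\Sigma_{ij}$ is connected and totally geodesic, with unit normal $c_{ij}$. Along $\Sigma_{ijl}$ the outer conormals of the three sheets are
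$$Jc_{ij},\quad Jc_{jl},\quad Jc_{li},\tag{2}$$
where $J$ is a quarter turn in the plane spanned by $c_{ij},c_{jl}$. A direct computation, using $\Delta\ell_i=-n\kappa\ell_i$, gives
$$\operatorname{div}(\rho\nabla\ell_i)=\lambda_i\sigma-(\kappa\rho+\mu\sigma)\ell_i.\tag{3}$$

A *Kirchhoff field* is a family $u_{ij}=-u_{ji}$ of Sobolev functions on the $\Sigma_{ij}$, with $\int_\Sigma(|\nabla u|^2\rho+u^2\sigma)<\infty$, whose traces satisfy
$$u_{ij}+u_{jl}+u_{li}=0\quad\text{on every }\Sigma_{ijl}.$$
It is *volume preserving* if $\sum_j\int_{\Sigma_{ij}}u_{ij}\sigma=0$ for all $i$. It is *trivial* if $u_{ij}=\langle K,c_{ij}\rangle$, where $K$ generates a one-parameter group of isometries of $M$.

## 3. The quantitative calibration

Fix $r\in(0,\frac12)$ so small that, at every point, the $c_i$ with $d_i\le2r$ span a regular simplex with unit edges. In Case S we also require $\{d_i,d_j\le2r\}\subset M$ for $i\ne j$. Both conditions can be met by compactness. Put $\bar d_i=\min(d_i,r)$.

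Choose a smooth $\theta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,r]$ and to $0$ on $[2r,\infty)$. Define
$$\theta_i=\prod_j\theta(\ell_{ij}),\qquad \bar c=\frac{\sum_l\theta_lc_l}{\sum_l\theta_l},\qquad \xi_i=\theta_i\,\Pi(c_i-\bar c).$$
Then $\theta_i=1$ where $d_i\le r$, and $\theta_i=0$ where $d_i\ge2r$. In particular $\xi_{ij}=\nabla\ell_{ij}$ where $d_i,d_j\le r$.

In Case S, $\xi_i$ has compact support in $M$. In Case G, $\xi_i$, $\nabla\xi_i$ and $\langle\xi_i,x\rangle$ are bounded. In both cases $\rho+|\operatorname{div}(\rho\xi_i)|\le C\sigma$.

**Lemma 1.** Let $\nu$ be a unit tangent vector, let $i\ne j$, and put $e=1-\langle\xi_{ij},\nu\rangle$. Then
$$e\ge\tfrac12|\nu-\xi_{ij}|^2,\qquad \langle\xi_i,\nu\rangle\ge\tfrac14-Ce.\tag{4}$$
Where $d_i,d_j\le r$,
$$e=\tfrac12|\nu-\nabla\ell_{ij}|^2+\tfrac\kappa2\ell_{ij}^2.\tag{5}$$

*Proof.* The points $\hat c_i=\theta_ic_i+(1-\theta_i)\bar c$ lie in the simplex $T=\operatorname{conv}\{c_l:\theta_l>0\}$, and $\xi_{ij}=\Pi(\hat c_i-\hat c_j)$. Thus $|\xi_{ij}|\le1$. The first inequality and (5) follow from
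$$2e=|\nu-\xi_{ij}|^2+1-|\xi_{ij}|^2.$$

For the second inequality, regard $e$ and $\langle\xi_i,\nu\rangle$ as continuous functions of the ambient unit vector $\nu$ and the weights $(\theta_l)$. The weights have maximum $1$ and are supported on a simplex with unit edges, so these parameters range over a compact set.

If $e=0$, then $\hat c_i,\hat c_j$ are distinct vertices of $T$. Since $\bar c$ lies in the relative interior of $T$, this forces $\theta_i=\theta_j=1$ and $\nu=c_{ij}$. By symmetry, $\langle\xi_i,\nu\rangle=\langle c_i-\bar c,c_{ij}\rangle=\frac12$. Compactness gives the claim. ∎

For a cluster $E$ put $A_{ij}=E_i\cap\Omega_j$ and $\delta_i=\int(\chi_{E_i}-\chi_{\Omega_i})\sigma$. Define
$$\mathcal E=\sum_{i<j}\int_{S_{ij}}(1-\langle\xi_{ij},\nu_{ij}\rangle)\rho,\qquad B=\sum_i\int_{E_i}\bar d_i\,\sigma,\qquad \varepsilon^2=\mathcal E+B,$$
$$D=P(E)-P(\Omega)-\langle\lambda,\delta\rangle.$$
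By Gauss–Green, $P(E)=\mathcal E+\sum_i\int_{E_i}\operatorname{div}(\rho\xi_i)$, and $\mathcal E$ vanishes for $\Omega$. Subtracting the two identities gives
$$D=\mathcal E-\sum_{i\ne j}\int_{A_{ij}}F_{ij}\,\bar d_i,\qquad F_{ij}\bar d_i:=\lambda_{ij}\sigma-\operatorname{div}(\rho\xi_{ij}).\tag{6}$$
On $\Omega_j$ we have $d_i=\ell_{ij}$. By (3), $F_{ij}=\kappa\rho+\mu\sigma$ on $\Omega_j\cap\{d_i<r\}$. Hence $F_{ij}$ is continuous on $\overline{\Omega_j}\cap M$, and $|F_{ij}|\le C\sigma$.

**Lemma 2.** Let $i,j,l$ be distinct indices.

(a) If $A\subset\Omega_j$ and $V(A)\le1$, then $V(A)^2\le C\int_A\bar d_i\sigma$.

(b) $\int_{S_{ij}}(|\nu_{ij}-\nabla\ell_{ij}|^2+\bar d_i^2+\bar d_j^2)\rho\le C\varepsilon^2$. Consequently $\operatorname{Exc}(E,\Omega)\le C\varepsilon^2$.

(c) For fixed $t>0$, $V(E_i\cap\{d_i\ge t\})=o(\varepsilon^2)$ as $\|E-\Omega\|\to0$.

(d) $\int_{E_i}|x|\,\bar d_i\sigma\le C\varepsilon^2$.

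(e) For every $L>1$ and all sufficiently small $t>0$, depending on $L$ but not on $E$,
$$\int_{A_{ij}\cap\{d_i<t,\ d_l<t,\ |x|\le L\}}\bar d_i\,\sigma\le C_L\,t\,\varepsilon^2.$$

*Proof.* (a) For $s\le r$, the set $\Omega_j\cap\{d_i<s\}$ lies in a slab and has volume at most $Cs$. So $V(A)\le Cs+s^{-1}\int_A\bar d_i\sigma$. Take $s^2=\int_A\bar d_i\sigma$. If this exceeds $r^2$, the claim is trivial.

(b) By (4) and Gauss–Green,
$$\tfrac14\int_{\partial^*E_i}\bar d_i^2\rho\le C\mathcal E+\int_{E_i}\operatorname{div}(\bar d_i^2\rho\,\xi_i)\le C\mathcal E+CB.$$
The normal term is controlled by (4) and $|\xi_{ij}-\nabla\ell_{ij}|\le C(\bar d_i+\bar d_j)$. A nonempty $\Sigma_{ij}$ is cut out by finitely many linear inequalities, so $\operatorname{dist}(\cdot,\Sigma_{ij})\le C(d_i+d_j)$. This gives the bound on $\operatorname{Exc}$.

(c) We may assume $t\le r$. By (b), the function $f=\chi_{E_i}\bar d_i^2$ satisfies $\int\rho\,|Df|\le C\varepsilon^2$. By coarea, some set $F=\{f>s\}$ with $0<s<t^2$ has perimeter at most $C\varepsilon^2/t^2$ in $M$. Moreover,
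$$E_i\cap\{d_i\ge t\}\subset F\subset E_i\setminus\Omega_i.$$
In all four spaces, the isoperimetric inequality gives $V(F)=o(P(F))$ as $V(F)\to0$.

(d) This is trivial in Case S. In Case G take $Y=-x/\sqrt{1+|x|^2}$. Homogeneity gives $|\langle x,\nabla\bar d_i\rangle|\le\bar d_i$, so
$$\operatorname{div}(\rho\bar d_iY)\ge(|x|-C)\rho\bar d_i.$$
On $S_{ij}$ we have $|\langle Y,\nu_{ij}\rangle|\le|\nu_{ij}-c_{ij}|+\min(1,|d_i-d_j|)$. Apply Gauss–Green on $E_i$ and use (b).

(e) Let $y$ be a point with $I(y)\supset\{i,j,l\}$. On a small neighbourhood of $y$ we have $d_i<r$, and $d_p\ge c>0$ for $p\notin I(y)$. By linear independence, there is a smooth field $W$ on this neighbourhood with
$$\langle W,\nabla\ell_{il}\rangle=1,\qquad\langle W,\nabla\ell_{ip}\rangle=0\quad\text{for }p\in I(y)\setminus\{l\}.$$
Let $\zeta\ge0$ be a cutoff supported there and equal to $1$ near $y$. Let $\psi$ equal $-1$ on $(-\infty,-t]$, equal $0$ on $[t,\infty)$, and be affine in between. Put
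$$Z=\zeta\,\ell_{ij}^+\,\psi(\ell_{il})\,W.$$
Since $\ell_{ij}^+\le d_i$,
$$\operatorname{div}Z\ge\frac{\zeta\,\ell_{ij}^+}{2t}\,\chi_{\{|\ell_{il}|<t\}}-C\bar d_i.$$
On $S_{ip}$ with $p\in I(y)$, the sign $\psi\le0$ gives $\langle Z,\nabla\ell_{ip}\rangle\le0$. Hence $\langle Z,\nu_{ip}\rangle\le C\bar d_i|\nu_{ip}-\nabla\ell_{ip}|$. For $p\notin I(y)$ we have $|Z|\le C\bar d_p^2$. Gauss–Green and (b) now give
$$\int_{E_i\cap\{|\ell_{il}|<t\}}\zeta\,\ell_{ij}^+\le Ct\varepsilon^2.$$
On the set in (e), $\ell_{ij}^+=d_i$ and $|\ell_{il}|=|d_i-d_l|<t$. For small $t$, that set is covered by a fixed finite number of the neighbourhoods $\{\zeta=1\}$. ∎

## 4. Linearization of arbitrary competitors

**Proposition 3.** Consider a sequence of clusters with $\|E-\Omega\|\to0$ and $0<\varepsilon\to0$. Along a subsequence, there is a Kirchhoff field $u$ with the following properties.

(i) If $\phi$ is continuous on $\overline{\Omega_j}\cap M$ and $|\phi|\le C\sigma$, then for $i\neq j$,
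$$\frac1\varepsilon\int_{A_{ij}}\phi\to\int_{\Sigma_{ij}}\phi\,u_{ij}^+,\qquad 
\frac1{\varepsilon^2}\int_{A_{ij}}\phi\,\bar d_i\to\frac12\int_{\Sigma_{ij}}\phi\,(u_{ij}^+)^2.$$

(ii) $\liminf\varepsilon^{-2}\mathcal E\ge\frac12\int_\Sigma(|\nabla u|^2+\kappa u^2)\rho$.

(iii) If $u$ is trivial, with associated isometries $\Phi_t$, then $\|E-\Phi_\varepsilon\Omega\|=o(\varepsilon)$.

*Proof.* **Step 1: away from the junctions.** We use the height function of [HL]. Let $U$ be relatively open and compactly contained in $\{I=\{i,j\}\}$. Parametrize a tube $T$ by
$$(y,s)\in U\times(-t,t)\longmapsto\sqrt{1-\kappa s^2}\,y+s\,c_{ij},$$
so that $s=\ell_{ij}$. Take $t<r$ so small that $d_l>t$ on $T$ for $l\ne i,j$. Put
$$h(y)=\int_{-t}^t(\chi_{E_i}-\chi_{\Omega_i})(y,s)\,ds.$$
Let $S=\partial^*E_i\cap T$. For small $\vartheta>0$, let $S_\vartheta$ be the part of $S_{ij}\cap T$ where $|\nu_{ij}-\nabla s|+|s|\le\vartheta$. By Lemma 2(b), $S\setminus S_\vartheta$ has area at most $C_\vartheta\varepsilon^2$.

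By BV slicing [AFP, §3.11], almost every slice $\{s:(y,s)\in E_i\}$ is a finite union of intervals. Its endpoints in $(-t,t)$ are the points of $S$ over $y$. At left endpoints $\langle\nu,\partial_s\rangle<0$, so these lie in $S\setminus S_\vartheta$.

Let $Y$ be the set of $y$ whose slice has a left endpoint in $(-t,t)$. Then $|Y|\le C\varepsilon^2$. For $y\notin Y$, the slice is $(-t,h(y))$. For $y\in Y$, there are at most twice as many right endpoints as left endpoints. By the area formula, the part of $S_\vartheta$ over $Y$ therefore has area $O(\varepsilon^2)$.

By Lemma 2(c), for each $t'>0$ the part of $E_i\triangle\Omega_i$ over $Y$ has volume at most $Ct'|Y|+o(\varepsilon^2)$. Its volume is thus $o(\varepsilon^2)$, and so is $\int_Y|h|$. Also $V(E_l\cap T)=o(\varepsilon^2)$ for $l\ne i,j$. Hence
$$E_i\cap T=\{s<h\},\quad E_j\cap T=\{s>h\}\qquad\text{up to volume }o(\varepsilon^2).\tag{7}$$
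In particular, $\int_Uh^2\le CB+o(\varepsilon^2)\le C\varepsilon^2$.

Let $G=\{y\notin Y:(y,h(y))\in S_\vartheta\}$. Its complement in $U$ is covered by $Y$, the projection of $S\setminus S_\vartheta$, and $\{|h|=t\}$. So $|U\setminus G|\to0$. Up to area $C_\vartheta\varepsilon^2$, the set $S$ is the graph of $h$ over $G$. Since $Dh$ is the push-forward of $D_y\chi_{E_i}$ to $U$,
$$Dh=p\,dy+\beta,\qquad|\beta|(U)\le C_\vartheta\varepsilon^2.$$
Here $p$ is the slope of the tangent plane on $G$, and $p=0$ elsewhere. On the graph over $G$ we have $|p|^2\le(1+C\vartheta)|\nu_{ij}-\nabla s|^2$. By (5), the contribution of $T$ to $\mathcal E$ is at least
$$\frac{1-C\vartheta}2\int_G(|p|^2+\kappa h^2)\rho.\tag{8}$$
Thus $\|p\|_2\le C\varepsilon$.

Fix $\vartheta$ and work on a compact part of a chart of $U$. The decomposition of $Dh$ gives $|h(\cdot+z)-h|\le f_1+f_2$, with $f_1,f_2\ge0$, $\|f_1\|_2\le C|z|\varepsilon$ and $\|f_2\|_1\le C|z|\varepsilon^2$. Since $|h|\le\frac12$,
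$$\int|h(\cdot+z)-h|^2\le\int(4f_1^2+2f_2)\le C(|z|^2+|z|)\varepsilon^2.$$
Apply the Kolmogorov–Riesz theorem, starting from a slightly larger $U$. Along a subsequence, $h/\varepsilon\to u_{ij}$ strongly in $L^2(U)$. For every $\vartheta$ it follows that $p/\varepsilon\rightharpoonup\nabla u_{ij}$ in $L^2(U)$.

By (7), the limit does not depend on $t$, and $u_{ji}=-u_{ij}$. A diagonal argument defines $u$ on all of $\Sigma$. Tubes over different interfaces are disjoint, so (8) gives (ii) after letting $\vartheta\to0$ and exhausting the interfaces.

By (7) and strong convergence, (i) holds with $A_{ij}\cap T$ and $U$ in place of $A_{ij}$ and $\Sigma_{ij}$. Since $B\le\varepsilon^2$, we also get $\int_\Sigma u^2\sigma\le2$.

**Step 2: nothing is lost outside the tubes.** Take
$$U=U_\tau=\{y\in\Sigma_{ij}:|y|<1/\tau,\ d_l(y)>\tau\text{ for }l\ne i,j\},$$
with $t\ll\tau$, and let $1<L<1/\tau$. Every point of $A_{ij}\setminus T$ satisfies one of the following:

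- $d_i\ge t$;
- $|x|>L$;
- $d_i,d_l<2\tau$ for some $l\ne i,j$.

Lemma 2(c), (d), (e) give
$$\limsup\varepsilon^{-2}\int_{A_{ij}\setminus T}\bar d_i\sigma\le C/L+C_L\tau.$$
The left side therefore tends to $0$ with $\tau$. By Lemma 2(a), so does $\limsup\varepsilon^{-1}V(A_{ij}\setminus T)$. This proves (i).

For (iii), note that in each tube $\Phi_\varepsilon\Omega$ is a graph of height $\varepsilon u_{ij}+O(\varepsilon^2)$. It thus differs from $E$ there by volume $o(\varepsilon)$. Computing the volume swept out by the interfaces gives $\|\Phi_\varepsilon\Omega-\Omega\|\le2\varepsilon\int_\Sigma|u|\sigma$. Of this, the tubes account for $2\varepsilon\int_{\bigcup U_\tau}|u|\sigma+o(\varepsilon)$. So, for small $\tau$, both $E$ and $\Phi_\varepsilon\Omega$ differ from $\Omega$ outside the tubes by an arbitrarily small multiple of $\varepsilon$.

**Step 3: the Kirchhoff condition.** Fix a point of a triple junction, say $\Sigma_{123}$, and a small neighbourhood on which $d_p\ge c>0$ for $p>3$. Let $\phi$ be smooth and supported there. By (4),
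$$\tfrac14\int_{\partial^*E_i}\phi^2\le\int_{E_i}\operatorname{div}(\phi^2\xi_i)+o(1)
=\int_{\partial\Omega_i}\phi^2\langle\xi_i,\nu\rangle+o(1)\le C\int_\Sigma\phi^2+o(1).\tag{9}$$
Extend $J$ from (2) by zero on the orthogonal complement of its plane. Put $Z_i=\phi\,\Pi Jc_i$ for $i\le3$, and $Z_i=0$ otherwise. For $i,j\le3$, the relation $\langle Jc_{ij},c_{ij}\rangle=0$ gives
$$|\langle Z_i-Z_j,\nu_{ij}\rangle|\le C|\phi|\,(|\nu_{ij}-\nabla\ell_{ij}|+\bar d_i+\bar d_j).$$
For the other pairs this bound is trivial. Gauss–Green, Lemma 2(b) and (9) yield
$$\Big|\sum_i\int_{E_i}\operatorname{div}Z_i\Big|\le C\varepsilon\big(\|\phi\|_{L^2(\Sigma)}+o(1)\big).$$
The same sum vanishes for $\Omega$. Subtract, divide by $\varepsilon$ and apply (i):
$$\Big|\sum_{ij=12,23,31}\int_{\Sigma_{ij}}u_{ij}\operatorname{div}(\phi\,\Pi Jc_{ij})\Big|\le C\|\phi\|_{L^2(\Sigma)}.$$
The field $\Pi Jc_{ij}$ is tangent to $\Sigma_{ij}$, so the divergence here equals the tangential divergence up to $O(|\phi|)$. Integrating by parts and using (2), we obtain
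$$\Big|\int_{\Sigma_{123}}\phi\,(u_{12}+u_{23}+u_{31})\Big|\le C\|\phi\|_{L^2(\Sigma)},$$
with $C$ independent of $\phi$. The right side can be made arbitrarily small without changing $\phi$ on the junction. Hence the traces sum to zero. ∎

## 5. The kernel of the second variation

The space of Kirchhoff fields embeds compactly in $L^2(\Sigma,\sigma)$. This is Rellich's theorem on each interface. In Case G one also uses $\int|x|^2u^2\rho\le C\int(u^2+|\nabla u|^2)\rho$, which follows by integrating $\operatorname{div}(u^2\rho x)$ over each conical interface. Thus there is a complete orthogonal system of solutions of
$$\int_\Sigma\langle\nabla u,\nabla v\rangle\rho=\Lambda\int_\Sigma uv\,\sigma\qquad\text{for all Kirchhoff fields }v.\tag{10}$$

**Proposition 4.** Every positive eigenvalue of (10) satisfies $\Lambda\ge\mu$. If equality holds, the eigenfunction is trivial. Consequently, a volume preserving Kirchhoff field with $\int_\Sigma|\nabla u|^2\rho\le\mu\int_\Sigma u^2\sigma$ is trivial.

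The inequality is the stability statement of [MX]. Like that paper, we use a weighted Reilly identity. We give a full proof because we need the equality case for Sobolev fields.

The last assertion of the proposition follows from the first two. An eigenfunction with $\Lambda=0$ is constant on each interface, and these constants sum to zero around each triangular face of $\operatorname{conv}\{c_i\}$. The 2-skeleton is simply connected, so $u_{ij}=t_i-t_j$. Volume preserving fields are exactly those orthogonal to all such fields.

We prove the first two assertions by induction on $n$. In Case S, the equation on each interface is
$$-w\Delta u+m\langle\nabla w,\nabla u\rangle=\Lambda u.\tag{11}$$

**Step 1: triple junctions.** Testing (10) with $v/\rho$ shows that $-\Delta u=F$ weakly against compactly supported Kirchhoff fields, with $|F|\le C(|u|+|\nabla u|)$ locally.

Near a point of $\Sigma_{ijl}$, identify the three sheets by rotations fixing the junction. The sum of $u_{ij},u_{jl},u_{li}$ solves a Dirichlet problem, and their differences solve Neumann problems. Odd and even reflection show that $u$ is $H^2$ up to the junction. They also show that $u$ is there an $H^2$ limit of smooth fields satisfying the same conditions:
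$$u_{ij}+u_{jl}+u_{li}=0,\qquad\partial_\eta u_{ij}=\partial_\eta u_{jl}=\partial_\eta u_{li},\tag{12}$$
where $\eta$ is the outer conormal. The conormals sum to zero, so
$$\nabla u_{ij}+\nabla u_{jl}+\nabla u_{li}=0\quad\text{on }\Sigma_{ijl}.\tag{13}$$

**Step 2: Case S with $n=2$.** Here $\Sigma$ is a great circle, or three arcs of length $L=\pi$ joining two vertices, or the tetrahedral network with edge length $L=\arccos(-\frac13)$.

We first show that $\int f'^2\ge\int f^2$ for continuous $H^1$ functions of mean zero on $\Sigma$. On the circle this is Wirtinger's inequality. In the other two cases, suppose the Laplacian of the network has an eigenvalue $\alpha^2$ with $0<\alpha<1$. Solving on each edge, the vertex values of the eigenfunction satisfy
$$\sum_{y\sim x}f(y)=3\cos(\alpha L)f(x).$$
The only eigenvalues of the adjacency matrix are $3$ and $3\cos L$. So the vertex values vanish, and then $f=0$ because $\alpha L<\pi$.

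Now orient $\Sigma_{ij}$ by $x\times c_{ij}$ and put $f=u_{ij}'$, which is symmetric in $i,j$. At a vertex, the three cyclically labelled edges all point outward or all point inward. By (12), $f$ is continuous and has mean zero. Summing (11) over the three edges shows that the outgoing derivatives of $f$ sum to zero. Differentiating (11) and using $w''=a-w$ gives $-(f''+f)=(\Lambda-a)f/w$. Therefore
$$(\Lambda-a)\int_\Sigma f^2/w=\int_\Sigma(f'^2-f^2)\ge0.$$
If $\Lambda>0$, then $f\not\equiv0$, so $\Lambda\ge a=\mu$. In the case of equality $f''+f=0$, so each $u_{ij}$ is the restriction of an affine function.

**Step 3: $u$ and $\nabla u$ are locally bounded.** For $n=2$ the equation is an ODE, so let $n\ge3$. In Case S, stereographic projection from $-x$ maps $\Sigma$, near $x$, conformally onto a cone as in Case G. It thus suffices to treat local solutions of $-\Delta u=F$, with $|F|\le C(|u|+|\nabla u|)$, on such a cone $\Sigma\subset\mathbb R^n$.

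For $x\in\Sigma$ put
$$N_u(x,R)=R^{-m/2}\|u\|_{H^1(\Sigma\cap B_R(x))},\qquad R(x)=\min_{l\notin I(x)}d_l(x)\in(0,\infty].$$
For $R\le\min(1,R(x))$, the set $\Sigma\cap B_R(x)$ is a cone with vertex $x$. Its link is a simplex configuration of Case S in $\mathbb S^{n-1}$, with $w=1$. By induction, the positive eigenvalues of the link are at least $m-1$.

Let $v$ minimize the Dirichlet integral among Kirchhoff fields in this ball with the boundary values of $u$. Separation of variables expands $v$ in orthogonal homogeneous terms. Their degrees $\alpha\ge0$ are such that $\alpha(\alpha+m-2)$ is an eigenvalue of the link. Hence $\alpha=0$ or $\alpha\ge1$, and $N_v(x,\cdot)$ is nondecreasing.

Testing the equation with $u-v$ and using Poincaré's inequality gives $N_{u-v}(x,R)\le CR\,N_u(x,R)$. Thus $N_u(x,R/2)\le(1+CR)N_u(x,R)$. By iteration,
$$N_u(x,R')\le CN_u(x,R)\qquad\text{for }R'\le R\le\min(1,R(x)).\tag{14}$$

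If instead $R\ge R(x)$, affine independence of the $c_i$ gives a point $x'$ with $I(x')\supsetneq I(x)$ and $|x-x'|\le CR$. Then $N_u(x,R)\le C'N_u(x',(C+1)R)$.

Alternate this enlargement with (14). After at most $q$ rounds, any small ball has been replaced by one whose radius is comparable to a fixed small number. So $N_u$ is bounded, locally uniformly in $x$ and uniformly for small $R$. Lebesgue differentiation proves the claim.

**Step 4: the Reilly identity.** Let $\Gamma=\{|I|\ge4\}$ and $\phi\in C_c^\infty(X\setminus\Gamma)$. On each interface,
$$\operatorname{div}(\Delta u\,\nabla u-\nabla^2u\,\nabla u)=\mathcal R:=(\Delta u)^2-|\nabla^2u|^2-\kappa(m-1)|\nabla u|^2.$$
The junctions are totally geodesic. So the conormal component of this vector field is $\partial_\eta u\,\Delta_Tu-\langle\nabla_T\partial_\eta u,\nabla_Tu\rangle$, where $T$ denotes derivatives along the junction. By (12), this sums to zero over the three sheets. Using the approximation from Step 1, we get
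$$\int_\Sigma\phi\,\mathcal R=\int_\Sigma\nabla^2u(\nabla u,\nabla\phi)-\Delta u\,\langle\nabla u,\nabla\phi\rangle.\tag{15}$$

With $\phi=\zeta^2$, Step 3 gives $\int\zeta^2|\nabla^2u|^2\le C\int(\zeta^2+|\nabla\zeta|^2)$ locally. Since $\Gamma$ has codimension at least two in $\Sigma$, logarithmic cutoffs around $\Gamma$ have Dirichlet energy tending to zero. It follows that $u\in H^2$ on bounded sets, and that (15) holds for all $\phi\in C_c^\infty(X)$.

By (13), $\langle\nabla u,\nabla\phi\rangle$ is a Kirchhoff field. Testing the equation with it turns (15) into
$$\int_\Sigma\phi\,\mathcal R+2\Delta u\,\langle\nabla u,\nabla\phi\rangle+\nabla^2\phi(\nabla u,\nabla u)=0.\tag{16}$$

In Case S with $m\ge2$, take $\phi=w^{1-m}$ near $\Sigma$. Let $\nabla^2_0u$ be the trace-free Hessian. Since $\nabla^2w=(a-w)g_\Sigma$, the integrand in (16) equals
$$\tfrac{m-1}m\big(w\Delta u-m\langle\nabla w,\nabla u\rangle\big)^2\sigma-(m-1)a|\nabla u|^2\rho-w^{1-m}|\nabla_0^2u|^2.$$
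By (10) and (11),
$$\int_\Sigma w^{1-m}|\nabla^2_0u|^2=\tfrac{m-1}m\,\Lambda(\Lambda-\mu)\int_\Sigma u^2\sigma.$$
In Case G, take $\phi=\rho\,\zeta(x/R)$ with a standard cutoff $\zeta$, and let $R\to\infty$. This gives
$$\int_\Sigma|\nabla^2u|^2\rho=\Lambda(\Lambda-1)\int_\Sigma u^2\sigma.$$

In both cases $\Lambda>0$ implies $\Lambda\ge\mu$. Equality forces each $u_{ij}$ to be the restriction of an affine function. On the sphere, this is because the divergence of $\nabla_0^2u=0$ gives $\Delta u+mu=m\alpha$ for a constant $\alpha$, and then $\nabla^2(u-\alpha)=-(u-\alpha)g_\Sigma$.

**Step 5: the equality case.** Let $\Lambda=\mu>0$. Write $u_{ij}=\alpha_{ij}+\langle y_{ij},x\rangle$ with $y_{ij}\perp c_{ij}$. Substitution in the equation determines $\alpha_{ij}$:
$$u_{ij}=\langle y_{ij},x-x_0\rangle,\qquad x_0=-b/a\ \text{ in Case S},\quad x_0=b\ \text{ in Case G}.$$

Let $x\in\Sigma_{ijl}$ and $y=y_{ij}+y_{jl}+y_{li}$. In Case G, (13) says that $y=0$. In Case S it says that $y=tx$ for some $t$. Then (12) gives $tw(x)/a=0$, so again $y=0$. By simple connectivity of the 2-skeleton, $y_{ij}=y_i-y_j$.

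Thus $\langle y_i-y_j,c_i-c_j\rangle=0$ on every edge. The edge graph of a simplex, or of a simplicial convex polytope of full dimension at least three, is infinitesimally rigid (Dehn; Whiteley [Wh]). This means that $y_{ij}=-Qc_{ij}$ for a skew matrix $Q$. Hence
$$u_{ij}=\langle K,c_{ij}\rangle,\qquad K=\Pi\,Q(x-x_0).$$
In Case G, $K$ is a rotation about $b$. In Case S, $K$ is a conformal field on $\mathbb S^n$ with
$$\tfrac1n\operatorname{div}K=-\langle Qb,x\rangle/a=\langle K,\nabla w\rangle/w.$$
It is therefore a Killing field of $w^{-2}g_{\mathbb S^n}$. ∎

## 6. Proofs of Theorems A and C

**Proposition 5.** In Cases S and G there are $\varepsilon_0,C>0$ with the following property. Suppose that $\|E-\Omega\|\le\varepsilon_0$, and that $\|E-\Omega\|\le\|E-g\Omega\|$ for all isometries $g$. Then
$$\mathcal E+B\le C\,(D+C|\delta|^2).$$

*Proof.* Otherwise there is a sequence of such clusters, indexed by $N\to\infty$, with $\|E-\Omega\|\to0$ and
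$$D+N|\delta|^2<\varepsilon^2/N.$$
We have $\varepsilon>0$, since $B=0$ implies $E=\Omega$. By (6), $D\ge\mathcal E-CB$. It follows that $\varepsilon^2\le CB\to0$ and $|\delta|=o(\varepsilon)$.

Let $u$ be given by Proposition 3. By part (i), $u$ is volume preserving, and
$$\tfrac12\int_\Sigma u^2\sigma=\lim B/\varepsilon^2>0.$$
By (6) and parts (i) and (ii),
$$0\ge\liminf\frac D{\varepsilon^2}\ge\frac12\int_\Sigma(|\nabla u|^2+\kappa u^2)\rho-\frac12\int_\Sigma(\kappa\rho+\mu\sigma)u^2
=\frac12\int_\Sigma(|\nabla u|^2\rho-\mu u^2\sigma).$$
So $u$ is trivial, by Proposition 4. Part (iii) then gives $\|E-\Omega\|\le\|E-\Phi_\varepsilon\Omega\|=o(\varepsilon)$. But part (i) gives $\|E-\Omega\|/\varepsilon\to2\int_\Sigma|u|\sigma>0$, a contradiction. ∎

**Proof of Theorem C.** Take $\varepsilon_0<\min(1,V(\Omega_1))$. The continuous function $g\mapsto\|E-g\Omega\|$ attains its minimum, because its lower limit is at least $V(\Omega_1)$ as $g$ leaves every compact set. For a minimizing $g$, apply Proposition 5 to $g^{-1}E$, which has $\delta=0$. Lemma 2(a) and (b) then give (1). ∎

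**Proof of Theorem A.** By the minimality theorem, $\Omega$ is the unique minimizer for its volumes, up to isometry. Hence $P(E)\to P(\Omega)$ implies $\inf_g\|E-g\Omega\|\to0$. On $\mathbb S^n$ this follows from BV compactness. In $\mathbb R^n$ it is [CLM, Theorem A.1], which states this implication for any cluster that is the unique minimizer up to isometry.

So there is $D_0>0$ such that Theorem C applies, after an isometry, whenever $P(E)-P(\Omega)\le D_0$. For larger deficits, the left side of (1) is at most $C+P(E)\le C'(P(E)-P(\Omega))$. ∎

**Remark (sharpness).** The exponent 2 cannot be lowered in any of the theorems. Let $\phi\not\equiv0$ be smooth and supported in a small interior part of one interface, with $\int\phi\,\sigma=0$. Displace that interface by $t\phi$, with an $O(t^2)$ correction to restore the volumes. By (6), the deficit is $O(t^2)$. The distance to the isometric copies of $\Omega$ is at least $c|t|$. Indeed, their interfaces lie in spheres or hyperplanes, so an approximation of order $o(t)$ would force $\phi$ to be real analytic.

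## 7. Proof of Theorem B

We reduce to dimension $k$ by penalizing first moments. This strategy is due to Barchiesi, Brancolini and Julin [BBJ], and Heilman [He] used it for partitions. The averaged variation in Step 4 below avoids any need for regularity of the minimizer.

In this section the Gaussian is centred at $0$, all integrals are weighted, and the constants $c,C$ depend only on $v$.

Fix a regular simplex $c_1,\dots,c_q\in\mathbb R^k$ with unit edges. For a linear isometry $R:\mathbb R^k\to\mathbb R^n$, put
$$d_i^R=\langle Rc_i,x\rangle+\lambda_i-\min_l(\langle Rc_l,x\rangle+\lambda_l),\qquad\Omega_i^R=\{d_i^R=0\}.$$
We use two facts from [MN1]. First, the volume vector of $\Omega^R$, as a function of $\lambda\in\{\sum\lambda_i=0\}$, is a diffeomorphism onto the open probability simplex. Second, these standard clusters are the only minimizers for their volumes.

Their perimeter $P_*$ is thus a smooth bounded function of the volumes, independent of $n$. Extend it by zero to the boundary of the simplex. Fix the $\lambda$ corresponding to $v$.

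For any cluster $E$, with volume vector $V$, define
$$z_i=\int_{E_i}x,\qquad A=\sum_iz_ic_i^{\mathsf T},\qquad W_R=\sum_i\int_{E_i}d_i^R,\qquad W=\min_RW_R.$$
Then $W_R=\operatorname{tr}(R^{\mathsf T}A)+\langle\lambda,V\rangle-\beta_0$, where $\beta_0$ depends only on $v$. Hence
$$W=\langle\lambda,V\rangle-\beta_0-\operatorname{tr}\sqrt{A^{\mathsf T}A},\qquad0\le W\le C.\tag{17}$$
The slab argument of Lemma 2(a), and the identity $\int_{\partial^*E_i}\nu=-z_i$, give
$$\|E-\Omega^R\|^2\le CW_R,\qquad\frac12\sum_{i<j}\int_{S_{ij}}|\nu_{ij}-Rc_{ij}|^2=D+W_R,\tag{18}$$
where $D=P(E)-P_*(v)-\langle\lambda,V-v\rangle$. It therefore suffices to prove, for all clusters,
$$W\le CF_0,\qquad F_0:=P(E)-P_*(V)+|V-v|^2.\tag{19}$$

**Step 1: dimension $n=k$.** Apply the identity in (18) to the translate of $\Omega^R$ with volumes $V$. This gives $P_*(V)\le P_*(v)+\langle\lambda,V-v\rangle$. So $D\le P(E)-P_*(V)$ for $V$ near $v$.

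If (19) fails, there is a sequence with $F_0/W\to0$, and hence $F_0\to0$. By BV compactness and uniqueness, its distance to the clusters $\Omega^R$ tends to zero. After a rotation, Proposition 5 gives $\mathcal E+B\le CF_0$. In the coordinates of Case G we have $d_i\le(1+|x|/r)\bar d_i$. So Lemma 2(d) gives $W\le C(\mathcal E+B)\le CF_0$, a contradiction.

**Step 2: a penalized problem in dimension $n$.** We have
$$A(\Omega^R)=-R\sum_{i<j}a_{ij}\,c_{ij}c_{ij}^{\mathsf T},$$
where the interface areas $a_{ij}>0$ do not depend on $n$. Also $|A(E)-A(\Omega^R)|\le C\|E-\Omega^R\|^{1/2}$. By (18), there is $t_0=t_0(v)>0$ such that $W\le t_0$ implies $A^{\mathsf T}A\ge c\,\mathrm{Id}$.

Choose a smooth nondecreasing function $\chi$ with $\chi(t)\le t$, equal to $t$ for $t\le t_0/2$, and constant for $t\ge t_0$. For a small $\tau=\tau(v)>0$, use (17) to write
$$F:=F_0-\tau\chi(W)=P(E)-H(V,A).$$
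We claim that $F\ge0$. Since $\chi(W)\ge cW$, this will prove (19).

Suppose $\inf F<0$. Clusters with $F<0$ satisfy $|V-v|^2\le\tau t_0$ and $P\le C$. By BV compactness, $F$ has a minimizer $E$. Let $S$ be the union of its interfaces. The function $H$ is bounded on the values attained by clusters, and it is smooth near $(V(E),A(E))$. At that point,
$$|\nabla H|\le C,\qquad\|\partial_A^2H\|_{\rm op}\le C\tau.$$

**Step 3: a moment bound.** For a unit vector $\omega$ and $s>0$, let $E^s=(\mathrm{Id}+s\,\omega\otimes\omega)E$. The area formula gives
$$P(E^s)\le(1+s)\int_Se^{-s\langle x,\omega\rangle^2}.$$
The derivatives of $V_i$ and $z_i$ at $s=0$ are
$$\int_{E_i}(1-\langle x,\omega\rangle^2),\qquad\int_{E_i}\big[(1-\langle x,\omega\rangle^2)x+\langle x,\omega\rangle\omega\big].$$
Their norms are bounded by absolute constants. Minimality thus gives $P(E^s)\ge P(E)-Cs-o(s)$. By Fatou's lemma,
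$$\int_S\langle x,\omega\rangle^2\le C.\tag{20}$$

**Step 4: the minimizer is a cylinder.** Let $e$ be a unit vector orthogonal to all $z_i$, and let $\zeta$ be a standard normal random variable. Put
$$T_\theta x=x+\big((\cos\theta-1)\langle x,e\rangle+\zeta\sin\theta\big)e,\qquad E^\theta=T_\theta^{-1}E.$$
If $x$ is a standard Gaussian vector independent of $\zeta$, then $T_\theta x$ is also a standard Gaussian vector. Changing variables gives
$$\mathbb E\,P(E^\theta)=\int_S\sqrt{1-\sin^2\theta\,\langle\nu,e\rangle^2},\qquad\mathbb E\,V(E^\theta)=V,$$
$$\mathbb E\,z_i(E^\theta)=z_i+(\cos\theta-1)\langle z_i,e\rangle e=z_i.$$

Along the translations $E-te$, the derivatives at $t=0$ are
$$V_i'=\langle z_i,e\rangle=0,\qquad z_i'=-\int_{\partial^*E_i}\langle\nu,e\rangle\,x.$$
By (20) and Cauchy–Schwarz, $|A'|^2\le C\int_S\langle\nu,e\rangle^2$.

The increment of $(V,A)$ from $E$ to $E^\theta$ has mean zero and equals $\theta\zeta\,(0,A')+O(\theta^2(1+\zeta^2))$. The implied constant may depend on $n$, which is fixed as $\theta\to0$. Taylor expansion of $H$ and minimality give
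$$0\le\mathbb E\,F(E^\theta)-F(E)\le-\frac{\theta^2}2(1-C\tau)\int_S\langle\nu,e\rangle^2+o(\theta^2).$$
If $C\tau<1$, then $\langle\nu,e\rangle=0$ almost everywhere on $S$.

Since $\sum z_i=0$, the $z_i$ span at most $k$ dimensions. After a rotation, $E=E'\times\mathbb R^{n-k}$ for a cluster $E'$ in $\mathbb G^k$. By (17), $F(E)=F(E')$. By Step 1, $F(E')\ge0$ if $\tau$ is small. This contradicts $F(E)<0$ and proves (19).

Taking $V=v$ in (18) and (19), with $R$ minimizing $W_R$, proves Theorem B. ∎
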